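\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\add}{\operatorname{add}}
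\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\phi}{\varphi}
\renewcommand{\hat}{\widehat}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\newtheorem{discuss}[thm]{Discussion}
\numberwithin{equation}{section}

\begin{document}
\title[Finite $F$-type and fundamental groups]{Finite $F$-type and the fundamental group of an $F$-split variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the \'etale fundamental group of a smooth projective $F$-split variety is virtually abelian. More precisely, some finite \'etale cover has the same fundamental group as its Albanese variety. No assumption is made on the dimension, the characteristic or the canonical class. In particular, weakly ordinary Calabi--Yau varieties satisfy the conclusion that over $\mathbb{C}$ comes from the theorems of Yau and Cheeger--Gromoll. As an application we describe the modules of finite $F$-type attached to $F$-periodic bundles over any $F$-pure standard graded normal isolated singularity. The main step shows that an infinite fundamental group forces large direct summands of $F^e_*\cO_X$ to be $F$-periodic.
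\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ be a smooth projective variety of dimension $n$ over $k$. Write $F$ for the absolute Frobenius and $\pi_1$ for the \'etale fundamental group. This paper is about the effect of the first property below on the objects in the other two.

\begin{defn}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item $X$ is \emph{$F$-split} if $\cO_X\to F_*\cO_X$ splits as a map of $\cO_X$-modules.
\item A vector bundle $\cE$ on $X$ is \emph{$F$-periodic} if $F^{e*}\cE\cong F^{f*}\cE$ for some $e<f$.
\item (\cite{DS}) Let $R$ be an $F$-finite normal local domain and $M$ a reflexive $R$-module. Put $M(e)=(F^{e*}M)^{**}$. Then $M$ has \emph{finite $F$-type} if there is one finitely generated module $N$ with $M(e)\in\add_R(N)$ for all $e$.
\end{enumerate}
\end{defn}

An $F$-periodic bundle on $X$ gives a module of finite $F$-type over the cone on $X$ \cite[Section 6]{DS}. By a theorem of Lange and Stuhler \cite{LS}, its high Frobenius pullbacks come from representations of $\pi_1(X)$. Conversely, each finite quotient of $\pi_1(X)$ yields $F$-periodic bundles. So one cannot classify these modules without knowing $\pi_1(X)$.

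Dao and Se \cite{DS} classified the modules of finite $F$-type over tame quotient singularities, and over complete intersections that are regular in codimension two. The relevant groups are finite for strongly $F$-regular singularities, by Carvajal-Rojas, Schwede and Tucker \cite{CST}; see Vial \cite{Vi} for globally $F$-regular varieties. Once $F$-regularity is weakened to $F$-splitting, finiteness is lost. The cone over an ordinary abelian variety, which appears in \cite[Section 2]{DS}, is the basic example. We show that it accounts for the whole failure.

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective $F$-split variety of dimension $n$. There is a finite \'etale cover $Y\to X$ whose Albanese morphism induces an isomorphism
\[
\pi_1(Y)\cong\pi_1(\Alb Y)\cong \Z_p^{\,g}\times\prod_{\ell\neq p}\Z_\ell^{2g},\qquad 0\leqslant g\leqslant n .
\]
In particular, $\pi_1(X)$ is virtually abelian.
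\end{thm}

The model for this statement is the fact that a complex projective manifold with $c_1=0$ has virtually abelian fundamental group, whose proof uses Ricci-flat metrics \cite{CG,Be}. In characteristic $p$, Mehta and Srinivas \cite{MS} treated $F$-split varieties with trivial tangent bundle. Ejiri \cite{Ej} showed that the Albanese morphism of an $F$-split variety is a fibration. Patakfalvi and Zdanowicz \cite{PZ} proved a Beauville--Bogomolov decomposition for $F$-split varieties with $K_X\sim 0$. Their theorem splits off an abelian factor, but does not bound the fundamental group of the remaining factor. Li and Liu \cite{LL} recently computed the infinitesimal part of Nori's fundamental group scheme of an $F$-split variety. As far as we know, Theorem~\ref{thm:main} is new already for weakly ordinary Calabi--Yau threefolds.

We also obtain the following.

\begin{enumerate}[label=(\arabic*),leftmargin=*]
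\item Over an $F$-pure standard graded normal isolated singularity, a single finite extension, \'etale on the punctured spectrum, reduces the modules attached to $F$-periodic bundles to objects of rank one. See Theorem~\ref{thm:modules} for the exact statement.
\item If $X$ is $F$-split and $\chi(X,\cO_X)\neq0$, then $\pi_1(X)$ is finite. The factor of augmented irregularity zero in a weakly ordinary Calabi--Yau variety also has finite fundamental group whenever it is smooth. See Corollaries~\ref{cor:chi} and \ref{cor:cy}.
\item In equal characteristic, the specialization map on $\pi_1$ is an isomorphism when the special fibre is $F$-split (Proposition~\ref{prop:sp}).
\end{enumerate}

Here is the idea of the proof. Suppose that $\pi_1(X)$ is infinite. Its Shafarevich quotient singles out subalgebras $\cB_e\subseteq F^e_*\cO_X$. On a high \'etale cover and for large $E$, a very small twist of $\cB_E$ is generically generated by global sections. These sections give an embedding of a sum of copies of $\cB_e$ into that twist. The Frobenius splitting turns the same sections into an embedding in the opposite direction. Comparing the two shows that $\cB_e$ has the numerical invariants of a trivial bundle, and is $F$-periodic when $k=\Fbar$ (Theorem~\ref{thm:tech}). This produces multiplicative formal coordinates at every point of $X$. They integrate to a flat morphism onto a variety with trivial tangent bundle, to which \cite{MS} applies.

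\section{Notation and preliminary results}

\begin{notn}\label{notn}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item A \emph{cover} is a connected finite \'etale cover. We put $K=k(X)$ and $\Pi=\pi_1(X)$. The absolute Galois group of a field $L$ is $\Gal(L)$.
\item We fix a very ample divisor $H$ on $X$. We write $\cG(t)=\cG\otimes\cO_X(tH)$ and $\deg\cG=c_1(\cG)\cdot H^{n-1}$. On a cover we use the pullback of $H$.
\item Throughout, $q=p^e$ and $Q=p^E$. We identify $F^e_*\cO_X$ with the subsheaf $\cO_X^{1/q}$ of the constant sheaf $K^{1/q}$.
\item When $X$ is $F$-split, we fix a splitting $\cO_X^{1/p}\to\cO_X$. Composing its $p$-power roots gives $\cO_X^{1/q}$-linear retractions
\[
\phi_e\colon \cO_X^{1/Q}\to\cO_X^{1/q}\qquad(E\geqslant e\geqslant0).
\]
We use the same name for their extensions $K^{1/Q}\to K^{1/q}$.
\item For a cover $\pi\colon Y\to X$ we have $\pi^*\cO_X^{1/q}=\cO_Y^{1/q}$. So the maps $\phi_e$ pull back to $Y$, and covers of $F$-split varieties are $F$-split.
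\end{enumerate}
\end{notn}

We will use three known theorems.

\begin{thm}\label{thm:known}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item \textup{(\cite{LS})} If $\cE$ is a vector bundle with $F^{a*}\cE\cong\cE$ for some $a>0$, then $\cE$ is associated with a representation $\Pi\to\GL_r(k)$ with finite image. In particular, it is trivial on some cover.
\item \textup{(\cite[Theorem 4.4]{La})} The slope semistable vector bundles on $X$ of a given rank, with $c_1$ numerically trivial and $\ch_2\cdot H^{n-2}=0$, form a bounded family.
\item \textup{(\cite[Lemma 1.1 and Theorem 1]{MS})} A smooth projective $F$-split variety with trivial tangent bundle has a cover which is an ordinary abelian variety.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lem:vanish}
Let $X$ be $F$-split and $\cG$ coherent. There is $t_0$ such that
\[
h^0(Y,\pi^*\cG(t))=\deg\pi\cdot\chi(X,\cG(t))
\]
for all $t\geqslant t_0$ and all covers $\pi\colon Y\to X$.
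\end{lemma}

\begin{proof}
Ample line bundles on the $F$-split variety $Y$ have no higher cohomology \cite{MR}. Resolve $\cG$ by sums of line bundles $\cO_X(-a)$, and let $t_0$ exceed all $a$ occurring in the first $n+1$ terms. Then $\pi^*\cG(t)$ has no higher cohomology for $t\geqslant t_0$. Now apply Riemann--Roch.
\end{proof}

The next lemma is contained in the work of Li and Liu \cite{LL}. We include a short proof.

\begin{lemma}\label{lem:Ftrivial}
Let $X$ be $F$-split. If $\cE$ is a vector bundle and $F^{l*}\cE$ is trivial, then $\cE$ is a direct sum of line bundles.
\end{lemma}

\begin{proof}
The bundles trivialized by $F^l$ form a Tannakian category, in which every object has an infinitesimal monodromy group scheme \cite{MSu}. A short exact sequence in this category pulls back to a sequence of trivial bundles, which splits. Since $X$ is $F$-split, $H^1(X,\cG)\to H^1(X,F^{l*}\cG)$ is injective for every bundle $\cG$. So the original sequence splits. Thus the monodromy group scheme of $\cE$ is connected and linearly reductive. It is diagonalizable by Nagata's theorem \cite[IV, \S3, 3.6]{DG}.
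\end{proof}

\begin{prop}\label{prop:sp}
Let $V$ be a complete discrete valuation ring of characteristic $p$ with algebraically closed residue field. Let $\cX\to\Spec V$ be smooth and projective with geometrically connected fibres. If the closed fibre $X_0$ is $F$-split, then the specialization map $\pi_1(\cX_{\bar\eta})\to\pi_1(X_0)$ is an isomorphism.
\end{prop}

\begin{proof}
The map is onto \cite[X]{SGA1}. So it suffices to extend a given Galois cover of $\cX_{\bar\eta}$ to a cover of $\cX$, after a finite extension of $V$. We may assume that the cover is defined over the fraction field of $V$. Let $\cY$ be the normalization of $\cX$ in it. By Epp's theorem \cite{Ep}, after a further extension the closed fibre $Y_0$ has multiplicity one along each of its components.

The Galois group permutes these components transitively. Hence the different is the divisor of $\varpi^c$ for some $c\geqslant 0$, where $\varpi$ is a uniformizer of $V$. So $T=\varpi^{-c}\Tr$ generates the reflexive $\cO_\cY$-module $\mathcal{H}om(\cO_\cY,\cO_\cX)$. The map $\cY\to\cX$ is flat in codimension two. Therefore the reduction $T_0$ generates $\mathcal{H}om(\cO_{Y_0},\cO_{X_0})$ over an open set $U\subseteq X_0$ whose complement has codimension at least two.

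Let $W$ be the normalization of a component of $Y_0$. Let $L$ be the separable closure of $k(X_0)$ in $k(W)$, and let $W'$ be the normalization of $X_0$ in $L$. Choose $q$ with $k(W)\subseteq L^{1/q}$, and consider
\[
\psi\colon\cO_W\subseteq\cO_{W'}^{1/q}\xrightarrow{\ \Tr^{1/q}\ }\cO_{X_0}^{1/q}\xrightarrow{\ \phi_0\ }\cO_{X_0}.
\]
On $L$, the map $\psi$ is the field trace, which is not zero. The composite of $\psi$ with $\cO_{Y_0}\to\cO_W$ equals $gT_0$ for a function $g$ on $Y_0|_U$. Since $W$ is normal and projective, $g$ is constant on $W$. It follows that $T_0$ does not vanish on $L$.

Let $I$ be the inertia group at the generic point of $W$. It is a $p$-group, because the ramification index is one. In the completed local ring at this point, the ring of $I$-invariants has residue field $L$, and $\Tr$ on it is $|I|$ times its own trace. If $I\neq1$, this makes $T_0$ vanish on $L$. So $I=1$. Thus $\cY\to\cX$ is \'etale in codimension one, and it is \'etale by purity.
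\end{proof}

\begin{cor}\label{cor:reduce}
If $X$ is $F$-split, then $\pi_1(X)\cong\pi_1(X_0)$ for a smooth projective $F$-split variety $X_0$ of dimension $n$ over $\Fbar$.
\end{cor}

\begin{proof}
Spread $X$ out over a finitely generated $\mathbb{F}_p$-domain. Being $F$-split means that $H^n(\omega)\to H^n(\omega^p)$ is nonzero \cite{MR}, so a general closed fibre is $F$-split. Dominate the local ring at such a point by a complete discrete valuation ring with algebraically closed residue field, and apply Proposition~\ref{prop:sp}. Recall that $\pi_1$ of a proper variety is unchanged by extension of the algebraically closed ground field.
\end{proof}

\section{The Shafarevich field}\label{sec:shaf}

We need the Shafarevich map of Campana \cite{Ca} and Koll\'ar \cite{Ko} in characteristic $p$. We give a construction, following their method.

Fix an algebraically closed field $k'$ of infinite transcendence degree over $k$. A point of $X(k')$ is \emph{generic} if it lies over the generic point of $X$. Any two generic points are conjugate under $\Aut(k'/k)$.

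\begin{defn}
The \emph{monodromy} of an integral closed subvariety $V\subseteq X_{k'}$ is the image of $\Gal(k'(V))$ in $\pi_1(X_{k'})=\Pi$. Equivalently, it is the image of $\pi_1$ of the normalization of $V$. We call $V$ \emph{small} if its monodromy is finite. Let $\delta$ be the largest dimension of a small subvariety through a generic point, and put $\gamma=n-\delta$.
\end{defn}

A finitely generated field extension induces a map of absolute Galois groups with open image. So smallness can be tested on any variety that dominates $V$.

\begin{lemma}\label{lem:unique}
Through a generic point $x$ there is exactly one small subvariety $V_x$ of dimension $\delta$.
\end{lemma}

\begin{proof}
Let $V\ni x$ be small of dimension $\delta$. Let $k_1\subset k'$ be algebraically closed, of finite transcendence degree over $k$, and such that $V$ and $x$ are defined over $k_1$. Let $y\in V(k')$ be generic over $k_1$. Then $y$ specializes to $x$, so it is a generic point of $X$.

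Let $V_1$ be any small subvariety of dimension $\delta$ through $y$. Choose a finitely generated extension $k_2$ of $k_1(y)$ over which $V_1$, its normalization $N$, and a point of $N$ above $y$ are defined. This point splits $\pi_1(N_{k_2})$ as $\pi_1(N_{\bar k_2})\rtimes\Gal(k_2)$. The first factor has finite image in $\pi_1(X_{k_1})=\Pi$ because $V_1$ is small. The second has finite image because $V$ is small.

Hence the closure of the image of $N_{k_2}\to X_{k_1}$ is small. It contains both $V$ and $V_1$, so $V_1=V$ by the maximality of $\delta$. This proves uniqueness at $y$, and $x$ is conjugate to $y$.
\end{proof}

\begin{prop}\label{prop:field}
There is a subfield $k\subseteq K_0\subseteq K$, algebraically closed in $K$ and of transcendence degree $\gamma$, such that the image $\Pi_0$ of $\Gal(KK_0^{\mathrm{sep}})$ in $\Pi$ is finite.
\end{prop}

\begin{proof}
Let $K_0$ consist of the functions in $K$ that are constant on $V_x$. It is algebraically closed in $K$. Let $k_V$ be the smallest field of definition of $V_x$ over $k$. By Lemma~\ref{lem:unique}, $\Aut(k'/k(x))$ fixes $k_V$. So $k_V^q\subseteq k(x)$ for some $q$.

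Let $y$ be as in the previous proof. An automorphism of $k'$ over $k$ taking $x$ to $y$ preserves $V_x=V_y$, so it fixes $k_V$. Therefore $k_V^q\subseteq K_0$, where we identify $K$ with $k(x)$.

The geometric generic fibre of the rational map defined by $K_0$ is irreducible, and it contains a dense open subset of $V_x$. It is also contained in $V_x$, because $x$ is generic on it and $V_x$ is defined over $\overline{K_0}$. So its closure is $V_x$, and both assertions follow.
\end{proof}

\begin{discuss}\label{dis:setup}
Replace $X$ by a cover whose group meets $\Pi_0$ trivially. Then $\Pi_0=1$, so $\Gal(K)\to\Pi$ factors through $\Gal(K_0)$. If $\gamma=0$, this says that $\Pi=1$. \emph{Until the end of Section~\ref{sec:flat} we assume that $X$ is $F$-split, $\Pi_0=1$ and $\gamma>0$}, except in the proof of Theorem~\ref{thm:main}.

Fix a cofinal tower of Galois covers $X_i\to X$. Their function fields are $K_i=K\otimes_{K_0}K_{0,i}$, with $K_{0,i}/K_0$ Galois. Let $Z$ be a normal projective model of $K_0$, let $f\colon X\dashrightarrow Z$ be the induced map, and let $Z_i$ be the normalization of $Z$ in $K_{0,i}$. Wherever $f$ is defined and $Z_i\to Z$ is \'etale, $X_i$ is the pullback of $Z_i$.

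Put $z=f(x)\in Z(k')$ and choose compatible points $z_i\in Z_i(k')$ above it. Every $Z_i\to Z$ is \'etale over $z$. So a subvariety of $Z_{k'}$ through $z$ also has a monodromy group in $\Pi$.
\end{discuss}

\begin{lemma}\label{lem:base}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item Every subvariety $W\subseteq Z_{k'}$ of positive dimension through $z$ has infinite monodromy.
\item The map $f$ restricts to a proper morphism $X^\circ\to Z^\circ$ of dense open subsets.
\item We have $\phi_e(K_0^{1/Q})=K_0^{1/q}$, and $K$ and $K_0^{1/q}$ are linearly disjoint over $K_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $f$ is flat at $x$. So $f^{-1}(W)$ has a component through $x$ of dimension $\delta+\dim W$ which dominates $W$. If $W$ had finite monodromy, this component would be small.

(2) Let $\Gamma\subseteq X\times Z$ be the closure of the graph of $f$. Suppose that a fibre of $\Gamma_{k'}\to X_{k'}$ has a component $\{b\}\times W$ of positive dimension with $z\in W$. Choose a subvariety $\widetilde W$ of the normalization of $\Gamma_{k'}$ that dominates it. At the generic point of $\widetilde W$, the pullbacks of $X_i$ and $Z_i$ agree. The first is trivial, since $\widetilde W$ maps to the point $b$. This contradicts (1).

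So the exceptional locus of $\Gamma\to X$ does not dominate $Z$. Remove its image from $Z$ and apply Zariski's main theorem.

(3) By (2), the generic fibre $X_\eta$ is proper with $H^0(X_\eta,\cO)=K_0$. Taking sections of $\phi_e$ over $X_\eta$ gives the first claim. In particular $(a,b)\mapsto\phi_0(ab)$ is a nondegenerate $K_0$-valued form on $K_0^{1/q}$. Suppose that $\sum c_jb_j=0$, where $c_j\in K$ and $(b_j)$ is a $K_0$-basis of $K_0^{1/q}$. Multiplying by the dual basis and applying the $K$-linear map $\phi_0$ gives $c_j=0$.
\end{proof}

Part (3) implies that $X_\eta$ is geometrically integral; compare \cite{GLP}.

Fix an effective very ample divisor $\Theta$ on $Z$. We write $\Theta$ also for its pullback to $Z_i$, and view $H^0(Z_i,m\Theta)$ as a subspace of $K_{0,i}$. The next result rests on the growth of Seshadri constants in a tower, an idea found over $\mathbb{C}$ in \cite{Ko,DD}. The passage from ordinary jets to Frobenius jets is as in \cite{MuS}.

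\begin{prop}\label{prop:jets}
For every $\varepsilon>0$ there is an index $i$ with the following property. For all large $Q$ there is an integer $0<m\leqslant\varepsilon Q$ such that the $Q$th roots of the elements of $H^0(Z_i,m\Theta)$ span $K_{0,i}^{1/Q}$ over $K_{0,i}$.
\end{prop}

\begin{proof}
We work over $k'$. Fix an integer $N\geqslant2\gamma/\varepsilon$. Call an integral curve $C\subseteq Z_i$ through $z_i$ \emph{short} if $\Theta\cdot C<(N+1)\mult_{z_i}C$. We claim that some $Z_i$ has no short curve.

Suppose not. Let $\Sigma_i\subseteq Z$ be the closure of the union of the images of the short curves of $Z_i$. The maps in the tower are \'etale at the marked points, so they take short curves to short curves. Hence the $\Sigma_i$ decrease, and they stabilize. Let $W$ be a component of the stable value, and let $w=\dim W>0$. For each large $i$, some component $W_i\ni z_i$ of the preimage of $W$ dominates $W$ and is the closure of a union of short curves.

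We have $\mult_{z_i}W_i\leqslant\mult_zW$, while $\Theta^w\cdot W_i\to\infty$ by Lemma~\ref{lem:base}(1). So for large $i$,
\[
\Theta^w\cdot W_i>(N+1)^w\mult_{z_i}W_i .
\]
Counting dimensions, for large $m$ there is a nonzero section of $m\Theta$ on $W_i$ that lies in $\m_{z_i}^{(N+1)m}$. It vanishes on every short curve in $W_i$, which is absurd. This proves the claim.

Choose $i$ as in the claim, and blow up the smooth point $z_i$, with exceptional divisor $\Xi$. Then $\Theta-(N+1)\Xi$ is nef, so $\Theta-N\Xi$ is ample. By Serre vanishing, the sections of $m\Theta$ surject onto $\cO_{z_i}/\m_{z_i}^{Nm}$ for large $m$. Take $m=\lceil\gamma Q/N\rceil$, which is at most $\varepsilon Q$ for large $Q$. Then $\m_{z_i}^{Nm}\subseteq\m_{z_i}^{[Q]}$, so $F^E_*\cO(m\Theta)$ is generated by global sections at $z_i$. Generic generation descends from $k'$ to $k$, and it is the assertion.
\end{proof}

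\section{Main technical results}

\begin{defn}
Put $B_e=KK_0^{1/q}\subseteq K^{1/q}$ and $\cB_e=\cO_X^{1/q}\cap B_e$.
\end{defn}

Thus $\cB_e$ is a sheaf of algebras, saturated in $\cO_X^{1/q}$ and hence reflexive, and $\cB_0=\cO_X$. By Lemma~\ref{lem:base}(3), it has rank $q^\gamma$, and $\phi_e(\cB_E)=\cB_e$.

\begin{thm}\label{thm:tech}
For every $e$ the following hold.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item $\cB_e$ has the same Hilbert polynomial as $\cO_X^{\oplus q^\gamma}$.
\item $F^{l*}\cB_e$ is semistable of degree zero for all $l\geqslant 0$.
\item $\cB_e$ is a self-dual direct summand of $\cO_X^{1/q}$.
\item If $k=\Fbar$, then $\cB_e$ is $F$-periodic.
\end{enumerate}
\end{thm}

\begin{proof}
The map $f$ is defined in codimension one, so $D=f^*\Theta$ is an effective divisor on $X$. Let $w\in H^0(Z,\Theta)\subseteq K_0$ be general. Then the divisor of poles of $w$ on $X$ is exactly $D$.

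Let $0<\varepsilon<1$, and choose $i$, $E\geqslant e$ and $m$ as in Proposition~\ref{prop:jets}. Let $\pi\colon Y=X_i\to X$ have degree $d$, and put $r=Q^\gamma$. We also write $D$ for its pullback to $Y$. For $j\in\Z$, let $\cM_j$ be the sheaf on $Y$ of elements $g\in K_iK_0^{1/Q}$ that satisfy
\[
\dv(g)+\tfrac jQ D\geqslant0 .
\]
This is a coherent sheaf of rank $r$. We have $\cM_0=\pi^*\cB_E$ and $\cM_{j+Q}=\cM_j\otimes\cO_Y(D)$.

\smallskip
\emph{Step 1: two embeddings.} By Proposition~\ref{prop:jets}, $H^0(Y,\cM_m)$ spans the field $K_iK_0^{1/Q}$ over $K_i$. So it contains a basis $g_1,\dots,g_s$ of this field over the subfield $K_iK_0^{1/q}$, where $s=r/q^\gamma$. Define
\begin{equation}\label{eq:sandwich}
\cM_{-m}\hookrightarrow(\pi^*\cB_e)^{\oplus s}\hookrightarrow\cM_m
\end{equation}
by $v\mapsto(\phi_e(vg_a))_a$ and $(b_a)\mapsto\sum b_ag_a$. The second map is injective because the $g_a$ form a basis. If $v$ is killed by the first map, then $\phi_e$ vanishes on $vK_iK_0^{1/Q}$. Since $\phi_e(1)=1$, this forces $v=0$. The same construction with $0$ in place of $e$ gives
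\begin{equation}\label{eq:sandwich0}
\cM_{-m}\hookrightarrow\cO_Y^{\oplus r}\hookrightarrow\cM_m .
\end{equation}

\smallskip
\emph{Step 2: the two ends are close.} Fix $t$ so large that Lemma~\ref{lem:vanish} applies to $\cO_X$, $\cO_X(2D)$ and $\cB_e$. This condition does not depend on $\varepsilon$. Put
\[
V_j=H^0(Y,\cM_j(t)),\qquad h_j=\frac{\dim V_j}{dr}.
\]
Multiplication by $w^{1/Q}$ maps $V_j$ into $V_{j+1}$. If $v$ and $w^{1/Q}v$ both lie in $V_j$, then $v\in V_{j-1}$, because $w$ has polar divisor $D$. So $V_j/V_{j-1}$ embeds in $V_{j+1}/V_j$. The differences $h_j-h_{j-1}$ are therefore nondecreasing, and
\[
h_m-h_{-m}\leqslant\frac{2m}{Q-m}(h_Q-h_m)\leqslant\frac{2\varepsilon}{1-\varepsilon}\,h_Q .
\]
By \eqref{eq:sandwich0}, $\cM_Q\subseteq\cM_{-m}\otimes\cO_Y(2D)$ embeds in $\cO_Y(2D)^{\oplus r}$. So $h_Q\leqslant\chi(X,\cO_X(2D+tH))$.

By \eqref{eq:sandwich}, \eqref{eq:sandwich0} and Lemma~\ref{lem:vanish}, both $\chi(\cB_e(t))/q^\gamma$ and $\chi(\cO_X(t))$ lie between $h_{-m}$ and $h_m$. Letting $\varepsilon\to0$ shows that they are equal. This holds for all large $t$, which proves (1). In particular $\deg\cB_e=0$.

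\smallskip
\emph{Step 3: semistability.} At the generic point of each component of $D$, multiplication by $w^{1/Q}$ takes $\cM_j$ onto $\cM_{j+1}$. So $\deg\cM_j-\deg\cM_{j-1}$ is independent of $j$, and it equals $dr(D\cdot H^{n-1})/Q$. Since $\deg\cM_{-m}\leqslant0$ by \eqref{eq:sandwich0}, we get
\[
\deg\cM_m\leqslant2\varepsilon\,dr\,(D\cdot H^{n-1}).
\]
Let $\cS\subseteq F^{l*}\cB_e$ be a subsheaf. Frobenius is flat, so $(\pi^*\cS)^{\oplus s}$ embeds in $F^{l*}\cM_m$. The quotient is generically generated by global sections, so it has nonnegative degree. Therefore $sd\deg\cS\leqslant p^l\deg\cM_m$, which gives
\[
\deg\cS\leqslant2\varepsilon\,p^lq^\gamma(D\cdot H^{n-1}).
\]
Letting $\varepsilon\to0$ proves (2).

\smallskip
\emph{Step 4.} The form $\phi_0(ab)$ is nondegenerate on the field $B_e$. It gives an injection $\cB_e\to\cB_e^*$ of reflexive sheaves of equal rank and degree, which must be an isomorphism. The composite $\cO_X^{1/q}\to\cB_e^*\cong\cB_e$ is then a retraction. This proves (3).

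By (3), $\cB_e$ is a vector bundle with $2c_1(\cB_e)=0$. By (1) and Riemann--Roch, $\ch_2(\cB_e)\cdot H^{n-2}=0$. So the bundles $F^{l*}\cB_e$ lie in a bounded family, by (2) and Theorem~\ref{thm:known}(2). If $k=\Fbar$, they are all defined over one finite field. Hence they fall into finitely many isomorphism classes, which proves (4).
\end{proof}

\begin{cor}\label{cor:graded}
Let $k=\Fbar$ and fix $e$. For large $i$, the pullback of $\cB_e$ to $X_i$ is a direct sum $\bigoplus_{L\in\Gamma_e}L$ of invertible subsheaves of $\cO_{X_i}^{1/q}$, with the following properties.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item Each $L$ is locally generated by $u^{1/q}$ for a unit $u$. It is generically generated by an element of $K_{0,i}^{1/q}$.
\item The set $\Gamma_e$ is uniquely determined, and it is a group under multiplication.
\item $\Gamma_e\cong(\Z/q)^\gamma$, and $\Gamma_e$ is the $q$-torsion subgroup of $\Gamma_{e+1}$.
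\end{enumerate}
\end{cor}

\begin{proof}
By Theorems~\ref{thm:tech}(4) and \ref{thm:known}(1), some $F^{l*}\cB_e$ is trivial on $X_i$ for large $i$. By Lemma~\ref{lem:Ftrivial}, the pullback of $\cB_e$ is then a sum of torsion line bundles.

For a torsion line bundle $L$ we have $\Hom(L,\cO^{1/q})=H^0(L^{-q})$. This space has dimension one if $L^q\cong\cO$, and is zero otherwise. So the summands are pairwise nonisomorphic and uniquely determined, and their local generators are $q$th roots of units. The product of two summands is a torsion line bundle contained in the pullback of $\cB_e$. It maps nontrivially to some summand, so it equals that summand. This gives (2) and the first half of (1).

The sheaf $\cB_e$ is generically generated by $K_0^{1/q}$. So each $L$ has a nonzero section over the generic fibre $X_\eta\otimes K_{0,i}$. All sections of $\cO^{1/q}$ over this fibre lie in $K_{0,i}^{1/q}$, which finishes (1).

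Finally, $\cB_{e+1}\cap\cO_X^{1/q}=\cB_e$ because $\phi_e(\cB_{e+1})=\cB_e$. Hence $\Gamma_e$ is the $q$-torsion of $\Gamma_{e+1}$. Since $|\Gamma_e|=q^\gamma$ for every $e$, (3) follows.
\end{proof}

When $K_0=K$, this is the decomposition of $F^e_*\cO$ into line bundles that appears in the work of Sannai and Tanaka \cite{ST}.

\section{The flat fibration}\label{sec:flat}

In this section $k=\Fbar$, until the proof of Theorem~\ref{thm:main}.

\begin{discuss}
The group $\Pi$ acts on $\Gamma_e$, so we may regard $\Gamma_e$ as a locally constant \'etale sheaf on $X$. Sending $\cO\cdot u^{1/q}$ to $u$ defines a map of \'etale sheaves
\begin{equation}\label{eq:kummer}
\Gamma_e\to\cO^\times/(\cO^\times)^q .
\end{equation}
By Corollary~\ref{cor:graded}(1), at the generic point both $\Gamma_e$ and this map are pulled back from $\Spec K_0$.

Let $\bL=\varprojlim\Gamma_e$, with $p$th powers as transition maps. It is a $\Z_p$-local system of rank $\gamma$. Replace $X$ by a suitable $X_i$, and $K_0$ by $K_{0,i}$. All the objects above pull back, so we may assume that \emph{$\bL/p^2\bL$ is constant}.

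Let $x$ now denote a closed point of $X$, and let $\hat\cO_x$ be the completed local ring. We have $\varprojlim\hat\cO_x^\times/(\hat\cO_x^\times)^q=1+\m_x$. So the maps \eqref{eq:kummer} give a homomorphism
\[
u_x\colon\bL_x\to1+\m_x\subset\hat\cO_x .
\]
\end{discuss}

\begin{lemma}\label{lem:coords}
Let $\lambda_1,\dots,\lambda_\gamma$ be a basis of $\bL_x$, and put $t_j=u_x(\lambda_j)-1$. Then $t_1,\dots,t_\gamma$ is a regular sequence, and $\hat\cO_x/(t_1,\dots,t_\gamma)$ is reduced.
\end{lemma}

\begin{proof}
The monomials $\prod u_x(\lambda_j)^{a_j/p}$ with $0\leqslant a_j<p$ form a basis of $\cB_1\otimes\hat\cO_x$. This module is a direct summand of $\hat\cO_x^{1/p}$. So the monomials are linearly independent modulo $\m_x$, and hence
\[
(t_1\cdots t_\gamma)^{p-1}\notin\m_x^{[p]} .
\]
Let $P$ be a prime of height $h$ containing the $t_j$. Then $P^{h(p-1)+1}\subseteq P^{[p]}$, since this holds after localizing at $P$ and $P^{[p]}$ is $P$-primary. Hence $h\geqslant\gamma$, so the sequence is regular. By Fedder's criterion \cite{Fe}, the quotient is $F$-pure and therefore reduced.
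\end{proof}

Let $\cV\subseteq X\times X$ be the closure of $X_\eta\times_{K_0}X_\eta$. It is a variety of dimension $2n-\gamma$ that contains the diagonal.

\begin{prop}\label{prop:relation}
$\cV$ is an equivalence relation on $X$, and its projections to $X$ are flat with reduced fibres. At each closed point $(x,x)$, its completed ideal is generated by the elements $u_x(\lambda)\otimes1-1\otimes u_x(\lambda)$, for $\lambda$ in a basis of $\bL_x$.
\end{prop}

\begin{proof}
Let $\cN$ be the normalization of $\cV$, with projections $p_1,p_2$ to $X$. The two embeddings of $K$ in $k(\cN)$ agree on $K_0$. This gives an isomorphism $\theta\colon p_1^*\bL\to p_2^*\bL$ at the generic point, compatible with the maps \eqref{eq:kummer}. It is the identity on the constant sheaf $\bL/p^2\bL$.

Since $\cN$ is normal, $\theta$ extends to all of $\cN$. The compatibility extends as well, because a unit of a normal domain that is a $q$th power in the fraction field is a $q$th power in the ring. So if $v\in\cN$ is a closed point over $(x,y)$, then
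\begin{equation}\label{eq:level}
p_1^*u_x(\lambda)=p_2^*u_y(\theta_v\lambda)\quad\text{in }\hat\cO_v,\qquad\text{for all }\lambda\in\bL_x .
\end{equation}

\smallskip
\emph{Step 1: local structure.} Choose a basis of $\bL_x$, and transport it to $\bL_y$ by $\theta_v$. By Lemma~\ref{lem:coords}, the resulting functions make $\hat\cO_x$ and $\hat\cO_y$ flat over $S=k[[t_1,\dots,t_\gamma]]$, with reduced closed fibres of dimension $\delta$. Put
\[
C=\hat\cO_x\,\hat\otimes_S\,\hat\cO_y .
\]
This is a complete intersection quotient of $\hat\cO_{(x,y)}$ of dimension $2n-\gamma$. It is flat over $\hat\cO_x$ and over $\hat\cO_y$, with reduced closed fibres.

We claim that $C$ is normal. Let $J_x\subseteq\hat\cO_x$ and $J_y\subseteq\hat\cO_y$ be the ideals of $\gamma\times\gamma$ minors of the Jacobian matrices of the $t_j$. Then $C$ is regular outside $V(J_x,J_y)$. The two closed fibres over $S$ are reduced, so $J_x$ and $J_y$ cut out subsets of dimension at most $\delta-1$ in them. Thus $V(J_x,J_y)$ has dimension at most $2\delta-2+\gamma=\dim C-2$. The claim follows from Serre's criterion.

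By \eqref{eq:level}, the map $\hat\cO_{(x,y)}\to\hat\cO_v$ factors through the domain $C$, which has the same dimension as $\hat\cO_v$. So $C$ is the formal branch of $\cV$ at $(x,y)$ that corresponds to $v$. As $C$ is normal, $\hat\cO_v=C$. We conclude that $\cN\to X\times X$ is unramified, and that $p_1$ and $p_2$ are flat with reduced fibres. Moreover, $v$ is determined by the triple $(x,y,\theta_v)$.

\smallskip
\emph{Step 2: injectivity.} The scheme $\cN\times_{p_2,X,p_1}\cN$ is flat over $X$ with geometrically irreducible generic fibre, so it is irreducible. Its normalization dominates $\cV$ through the two outer projections, and therefore maps to $\cN$. Under this map the isomorphisms $\theta$ compose, since they do so generically. So, given $v$ over $(x,y)$ and $v'$ over $(y,y')$, there is a point over $(x,y')$ with isomorphism $\theta_{v'}\theta_v$. Likewise, the symmetry of $\cV$ gives a point over $(y,x)$ with isomorphism $\theta_v^{-1}$.

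It follows that the $\theta_v$ with $v$ over $(x,x)$ form a finite subgroup of $\GL(\bL_x)$. They are congruent to $1$ modulo $p^2$, and this congruence subgroup is torsion-free. So they all equal $1$. Consequently any two points over the same $(x,y)$ have the same $\theta$, and they coincide by Step 1.

Thus $\cN\to X\times X$ is finite, unramified and injective, and $\cN=\cV$. The relation $\cV$ is reflexive and symmetric. It is transitive on points, and hence as a scheme, because $\cV\times_X\cV$ is reduced. The description of the ideal is Step 1 with $y=x$ and $\theta_v=1$.
\end{proof}

\begin{thm}\label{thm:fibration}
There is a flat morphism $g\colon X\to Z'$ with reduced connected fibres, onto a smooth projective $F$-split variety of dimension $\gamma$ with trivial tangent bundle. It induces an isomorphism $\pi_1(X)\cong\pi_1(Z')$.
\end{thm}

\begin{proof}
A flat proper equivalence relation on a projective variety is effective, with projective quotient \cite[Theorem 2.9]{AK}. So there is a faithfully flat morphism $g\colon X\to Z'$ with $X\times_{Z'}X=\cV$. Its fibres are reduced, and $Z'$ is regular because $X$ is. The function field of $Z'$ is $K_0$. Hence $g_*\cO_X=\cO_{Z'}$, and pushing forward the splitting shows that $Z'$ is $F$-split.

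Since $\Gamma_1$ is constant, applying $d\log$ to the image of a basis under \eqref{eq:kummer} gives global $1$-forms $\omega_1,\dots,\omega_\gamma$ on $X$. Consider the image of the ideal of $\cV$ in the conormal sheaf $\Omega_X$ of the diagonal. On one hand it is $g^*\Omega_{Z'}$, which embeds in $\Omega_X$ since $g$ is separable. On the other hand, by Proposition~\ref{prop:relation} it is generated by the $\omega_j$. So the rank $\gamma$ bundle $g^*\Omega_{Z'}$ is trivial. Then so is $\Omega_{Z'}=g_*g^*\Omega_{Z'}$.

By \cite[X, 1.4]{SGA1}, the sequence
\[
\pi_1(X_{\bar\eta})\to\pi_1(X)\to\pi_1(Z')\to1
\]
is exact. The first map is trivial, because each $X_i$ is the pullback of $Z_i$ over a dense open subset of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Now let $k$ and the $F$-split variety $X$ be arbitrary. We claim that $\pi_1(X)$ has an open subgroup isomorphic to the fundamental group of an ordinary abelian variety of dimension at most $n$. By Corollary~\ref{cor:reduce} we may take $k=\Fbar$ for this claim, and we may pass to covers. So we are in the situation of Discussion~\ref{dis:setup}. If $\gamma=0$, the group is trivial. If $\gamma>0$, the claim follows from Theorems~\ref{thm:fibration} and \ref{thm:known}(3).

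Return to the original $X$, and let $Y$ be the cover given by this subgroup. Then $\pi_1(Y)$ is abelian and torsion-free. The map $\pi_1(Y)^{\mathrm{ab}}\to\pi_1(\Alb Y)$ is onto with finite kernel \cite[Lemma 5]{KL}. So it is an isomorphism.
\end{proof}

\section{Modules of finite \texorpdfstring{$F$}{F}-type}

\begin{cor}\label{cor:bundles}
Let $X$ be $F$-split. Let $\pi\colon Y\to X$ be as in Theorem~\ref{thm:main}, with Albanese morphism $a$. Let $\cE$ be an $F$-periodic bundle on $X$.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item For large $e$ we have $\pi^*F^{e*}\cE\cong a^*\bigoplus_jL_j\otimes U_j$. Here the $L_j$ are torsion line bundles on $\Alb Y$, and each $U_j$ is an iterated extension of copies of $\cO_{\Alb Y}$.
\item If $F^{b*}\cE\cong\cE$ for some $b>0$ and $\cE$ is stable, then $\cE$ has rank at most $\deg\pi$.
\item If $\pi_1(X)$ is finite, then $\pi^*\cE$ is a direct sum of line bundles from the finite group $\Pic(Y)_{\mathrm{tors}}$.
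\end{enumerate}
\end{cor}

\begin{proof}
For large $e$, Theorem~\ref{thm:known}(1) shows that $F^{e*}\cE$ comes from a representation of $\pi_1(X)$ with finite image. Its restriction to the abelian group $\pi_1(Y)=\pi_1(\Alb Y)$ is a direct sum of characters tensored with unipotent representations. This gives (1).

In (2) we may take $e=0$, and the representation is irreducible. Its restriction to $\pi_1(Y)$ contains a character. So it is a quotient of the representation induced from that character, which has dimension $\deg\pi$.

In (3), $Y$ is simply connected, so $\pi^*F^{e*}\cE$ is trivial and Lemma~\ref{lem:Ftrivial} applies. The group $\Pic(Y)$ is finitely generated because $\Alb Y=0$.
\end{proof}

\begin{thm}\label{thm:modules}
Let $(A,\m)$ be a standard graded normal $F$-pure $k$-algebra of dimension at least two, such that $X=\Proj A$ is smooth. Put $R=A_\m$. There is a finite extension $R\subseteq S$ of normal local domains, \'etale over the punctured spectrum, with the following properties. Let $\cE$ be any $F$-periodic bundle on $X$, and let $M=\Gamma_*(\cE)_\m$ be its module of finite $F$-type.
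\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item For large $e$, the module $M(e)\otimes_RS$ is an iterated extension of torsion line bundles on the punctured spectrum of $S$.
\item If $\pi_1(X)$ is finite, then $(M\otimes_RS)^{**}\in\add_S(N)$. Here $N$ is a fixed direct sum of divisorial ideals with torsion classes, independent of $\cE$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $A$ is $F$-pure, $X$ is $F$-split. Take $\pi\colon Y\to X$ as in Theorem~\ref{thm:main}. Let $S$ be the localization of $\bigoplus_{j\geqslant0}H^0(Y,\pi^*\cO_X(j))$ at its irrelevant ideal. The punctured spectrum of $S$ is the pullback of that of $R$ along $\pi$, and on it $M(e)\otimes_RS$ is the pullback of $\pi^*F^{e*}\cE$. Reflexive $S$-modules are determined by their restrictions to the punctured spectrum. So both claims follow from Corollary~\ref{cor:bundles}.
\end{proof}

\section{Geometric applications}

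\begin{cor}\label{cor:chi}
If $X$ is $F$-split and $\chi(X,\cO_X)\neq0$, then $\pi_1(X)$ is finite.
\end{cor}

\begin{proof}
Suppose that $\pi_1(X)$ is infinite, and take $Y$ as in Theorem~\ref{thm:main}. Then $\Alb Y$ is ordinary of positive dimension, so $Y$ has a line bundle $L$ of order $p$. We have $L\otimes F_*\cO_Y\cong F_*\cO_Y$. By the Krull--Schmidt theorem, $\cO_Y\oplus L$ is a direct summand of $F_*\cO_Y$. But $h^j(F_*\cO_Y)=h^j(\cO_Y)$ for all $j$, so $L$ has no cohomology. Thus $\chi(\cO_Y)=\chi(L)=0$, and hence $\chi(\cO_X)=0$.
\end{proof}

\begin{cor}\label{cor:cy}
Suppose that $\omega_X\cong\cO_X$ and that Frobenius acts bijectively on $H^n(X,\cO_X)$. Then $\pi_1(X)$ is virtually abelian. It is finite if and only if every cover of $X$ has trivial Albanese variety.
\end{cor}

\begin{proof}
The hypotheses imply that $X$ is $F$-split \cite{MR}. Apply Theorem~\ref{thm:main}.
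\end{proof}

The following examples show that the hypotheses of Theorem~\ref{thm:main} cannot simply be dropped.

\begin{eg}
(a) Let $X$ be the union of coordinate lines in projective space defined by the Stanley--Reisner ring of a connected graph. Then $X$ is $F$-split, while $\pi_1(X)$ is free profinite of rank the first Betti number of the graph. So some condition on the singularities is needed.

(b) $F$-splitting cannot be replaced by ordinarity in the sense of Bloch and Kato. An ordinary curve of genus at least two has a fundamental group that is not virtually abelian.

(c) It is necessary to pass to a cover. For odd $p$, let $X$ be the quotient of a product of two ordinary elliptic curves by $(x,y)\mapsto(x+\tau,-y)$, where $\tau$ has order two. Then $X$ is $F$-split and $\pi_1(X)$ is not abelian.
\end{eg}

\begin{question}
Let $X$ be a normal projective $F$-split variety. Is the fundamental group of its smooth locus virtually nilpotent? Is it virtually abelian when $X$ has strongly $F$-regular singularities?
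\end{question}

\end{document}
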